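\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rec}{\operatorname{rec}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

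\begin{document}

\title{Vanishing of unipotent radicals in families of mixed motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a family of Nori motives over a variety $S$ defined over a number field, with weight graded pieces generated by an abelian scheme. We study the algebraic points of $S$ at which the unipotent radical of the motivic Galois group vanishes. Assume that the family is primitive and that this vanishing is unlikely for reasons of dimension. We prove that, outside a proper closed subset, there are $O(H^\varepsilon)$ such points of logarithmic Faltings height at most $H$, over all number fields together. The dimension of $S$ and the number of weights are arbitrary. The arithmetic input is a polynomial bound for Galois invariant torsion in every tensor construction of nonzero weight on an abelian variety. We give applications to blended extensions and to Ceresa classes.
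\end{abstract}
\maketitle

\section{Introduction}

For a Nori motive $M$ over $\overline\QQ$, write $\fu(M)$ for the Lie algebra of the unipotent radical of its motivic Galois group. It is zero exactly when $M$ is the direct sum of its weight graded pieces. Suppose there are three such pieces $A_1,A_2,A_3$, so that $M$ is a blended extension in the sense of Grothendieck \cite{Gr}. Eskandari \cite{Es} separates $\fu(M)$ into two parts. The first is computed from the extensions $L$ of $A_2$ by $A_1$ and $N$ of $A_3$ by $A_2$. The second is governed by the extensions of $A_3$ by $A_1$ in the tannakian category generated by $M$, and is much less accessible. For 1-motives everything can be read off from the Hodge realization, by Andr\'e \cite{An21}. In general there is no known way even to decide whether $\fu(M)=0$.

We ask how often this vanishing occurs when $M$ moves in a family. For 1-motives this is the relative Manin--Mumford problem. It was taken up by Masser and Zannier \cite{MZ}, treated for one-parameter families of semiabelian surfaces by Bertrand, Masser, Pillay and Zannier \cite{BMPZ}, and solved for abelian schemes by Gao and Habegger \cite{GH}. These proofs need a polynomial bound for the order of a torsion point, of the kind obtained by Masser \cite{Ma} and David \cite{Da} through transcendence theory on the ambient algebraic group. Extensions of more general motives are not points of an algebraic group.

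Beyond 1-motives, the results we know of concern either the geometry of the splitting locus or its points of bounded degree. Terenzi \cite{Te} shows that the locus is a Galois stable countable union of subvarieties. For the Ceresa normal function, Hain \cite{Ha} and Kerr and Tayou \cite{KT} show that the positive-dimensional part of the torsion locus is not Zariski dense, and Gao and Zhang \cite{GZ} prove a Northcott property for the height of the cycle. Over a curve, points of bounded degree are controlled by Cadoret and Tamagawa \cite{CT}. Here we count points of all degrees, over a base of any dimension.

Let $S$ be a smooth geometrically connected quasi-projective variety of positive dimension over a number field $K\subset\CC$, and let $\cA\to S$ be an abelian scheme. Let $M$ be a Nori motivic local system on $S$ such that $\Gr^WM$ lies in the tannakian category generated by $h_1(\cA)$ and $\QQ(1)$. Put
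\[
\Sigma(M)=\{s\in S(\overline K):\fu(M_s)=0\}.
\]
Let $\fn$ be the Lie algebra of the unipotent radical of the algebraic monodromy group of $M$, and set
\[
u(M)=\dim \fn_\CC/F^0\fn_\CC\ \geq\ \tfrac12\dim\fn .
\]
We call $M$ \emph{primitive} if its connected monodromy group does not shrink on any positive-dimensional subvariety through a Hodge generic point. This always holds over a curve. Lemma \ref{lem:prim} gives a criterion in higher dimension. We write $h(A)$ for the maximum of $1$ and the stable logarithmic Faltings height of $A$.

\begin{thmA}\leavevmode
\begin{itemize}[wide]
\item[(a)] (Torsion in nonzero weight.) Let $g\geq1$, $n\geq0$ and $j$ be integers with $n\neq2j$. There are constants $c,\kappa$, depending only on $g,n,j$, with the following property. If $A$ is an abelian variety of dimension $g$ over any number field $k$, with adelic Tate module $T$, then every element of
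\[
\bigl(T^{\otimes n}(-j)\otimes\QQ/\ZZ\bigr)^{\operatorname{Gal}(\overline k/k)}
\]
has order at most $c\,([k:\QQ]\,h(A))^\kappa$. {\em (See \S\ref{sec:torsion}.)}

\item[(b)] (Counting the split fibers.) Suppose that $M$ is primitive and that $\dim S<u(M)$. For every $\varepsilon>0$ there are a proper Zariski closed subset $Z\subset S$ and a constant $c$ such that, for all $H\geq1$,
\[
\#\{s\in\Sigma(M)\setminus Z:\ h(\cA_s)\leq H\}\ \leq\ cH^\varepsilon .
\]
In particular, for every $a>0$, the points $s\in\Sigma(M)$ with $h(\cA_s)\leq a[K(s):K]^a$ are not Zariski dense in $S$. {\em (See \S\ref{sec:count}.)}

\item[(c)] (Non-density.) In the situation of (b), suppose also that the tannakian category generated by $M$ contains the 1-motive of a non-degenerate section of an abelian scheme over $S$. Then $\Sigma(M)$ is not Zariski dense in $S$. {\em (See \S\ref{sec:nondeg}.)}
\end{itemize}
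\end{thmA}

For $(n,j)=(1,0)$, part (a) is the known polynomial bound for torsion points. For a fixed $A$ and varying $k$, related information comes from the homotheties in the Galois image \cite{Wi}, and Zywina \cite{Zy} controls that image at each prime beyond a polynomial bound. What (b) requires is a single bound for all primes and prime powers together, polynomial as both $A$ and $k$ vary. We get it by reducing to weight one. By Kempf's theory of instability \cite{Ke}, an invariant tensor forces either a failure of semisimplicity on $T$ or a relation between determinant characters. The Nullstellensatz makes this alternative quantitative. The isogeny estimates of Masser and W\"ustholz then bound the first possibility, and class field theory bounds the second. The use of instability flags to study tensor products goes back to Ramanan and Ramanathan \cite{RR}, and Richard and Yafaev \cite{RY} have combined invariant theory with Faltings' theorems to bound Galois orbits in a fixed Hecke orbit. The passage from (a) to (b) follows the strategy of Pila and Zannier \cite{PZ}.

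We should say what is not proved. One expects the conclusion of (c) under the hypotheses of (b) alone. Part (b) reduces this to a height bound polynomial in the degree, which we do not have in general (see Remark \ref{rem:height}). We also do not prove the motivic Hodge conjecture for these motives, nor Deligne's conjecture on extensions of 1-motives \cite[\S2.4]{De}, a case of which is the issue left open in \cite{Es}. Theorem A does not depend on either conjecture.

\medskip\noindent
{\bf Application to blended extensions and Ceresa classes.} Part (c) applies to families of blended extensions in which $L$ and $N$ may both split on a dense set of fibers. It shows that the second part of $\fu(M_s)$ described above is nonzero at all such points outside a proper closed subset. Part (b) applies to the extension of Nori motives defined by the Ceresa cycle, in every genus $g\geq3$. See \S\ref{sec:app}.

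\medskip\noindent
{\bf A word on conventions and notation.} Motives are Nori motives with rational coefficients \cite{HM}. For motivic local systems see \cite{IM} and \cite[\S1]{Te}. We take $\overline K$ inside $\CC$, write $G_k$ for the absolute Galois group of $k$, and write $\chi$ for the cyclotomic character. The motive $h_1(A)$ has weight $-1$, so $h_1(A)^{\otimes n}(-j)$ has weight $2j-n$. Definable means definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$.

\section{The setup and initial considerations}

\subsection{}\label{sec:data}
Let $K,S,\cA,M$ be as in the introduction. In proving (b) and (c) we may enlarge $K$, shrink $S$, or pass to a finite \'etale cover. After doing so we have the following properties. They are all that we use about Nori's category.

\begin{itemize}
\item[(F1)] The Betti realization of $M$ has a lattice $M_\ZZ$, which underlies an admissible graded-polarizable variation of mixed Hodge structure on $S(\CC)$. The local system $M_\ZZ\otimes\widehat\ZZ$ comes from a lisse sheaf on $S$. The fibers at $s\in S(\overline K)$ are the realizations of the motive $M_s$ over $K(s)$.
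\item[(F2)] For $w<0$, the lattice $\Gr^W_w\End(M_\ZZ)$ embeds in a finite direct sum of lattices $H_1(\cA,\ZZ)^{\otimes n}(-j)$ with $2j-n=w$, compatibly with the lisse sheaves.
\item[(F3)] The set $\Sigma(M)$ is stable under $G_K$.
\end{itemize}
Property (F1) holds because $M$ is generically a subquotient of a Tate twist of the relative cohomology of a pair. Property (F2) follows from our assumption on $\Gr^WM$ and the semisimplicity of pure motives. Property (F3) is proved in \cite[\S4]{Te}.

\subsection{}\label{sec:grading}
A \emph{grading} of a vector space with an increasing filtration $W$ is an endomorphism $Y$ that preserves $W$ and acts on $\Gr^W_w$ as multiplication by $w$. Such a $Y$ is diagonalizable, and its eigenspaces split $W$. A filtration $F$ preserved by $Y$ is therefore determined by $Y$ and $\Gr^WF$.

A mixed Hodge structure has at most one real grading that preserves $F$. Indeed, the difference of two such gradings is a real element of $W_{-1}\End\cap F^0\End$, and so is zero.

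If $s\in\Sigma(M)$, the weight filtration of $M_s$ splits in a unique way. The corresponding endomorphism of $M_s$ gives a grading
\[
Y_s\in\End(M_{\QQ,s})
\]
that preserves $F_s$ and commutes with $G_{K(s)}$. Let $\nu(s)$ be the least positive integer such that $\nu(s)Y_s\in\End(M_{\ZZ,s})$.

\subsection{}\label{sec:monodromy}
Let $\cP$ be the Zariski closure of the monodromy of $M_\QQ$. We may assume that $\cP$ is connected, that the monodromy is trivial modulo $3$, and that the local monodromy at infinity is unipotent. The unipotent radical $\cN$ of $\cP$ is the subgroup acting trivially on $\Gr^WM$, and its Lie algebra is $\fn$.

After parallel transport to a base point, all the Hodge filtrations $F_s$ lie in one $\cP(\CC)$-orbit $\check D$ (see \cite{Ch,GK}). The orbits of $\cN(\CC)$ in $\check D$ have dimension $u(M)$. Since $\fn_\RR\cap F^0=0$, we have $u(M)\geq\frac12\dim\fn$.

\begin{lemma}\label{lem:codim}
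Let $C$ be a complex algebraic set of gradings with $\dim C\leq1$. The filtrations $F\in\check D$ preserved by some $Y\in C$ form a constructible set of codimension at least $u(M)-1$.
\end{lemma}

\begin{proof}
Let $\check D_{\mathrm{gr}}$ be the image of $\check D$ under $F\mapsto\Gr^WF$. This map is constant on the orbits of $\cN(\CC)$, so $\dim\check D_{\mathrm{gr}}\leq\dim\check D-u(M)$. By \S\ref{sec:grading}, the set of pairs $(Y,F)\in C\times\check D$ such that $Y$ preserves $F$ injects into $C\times\check D_{\mathrm{gr}}$.
\end{proof}

\subsection{}\label{sec:generic}
A point of $S(\CC)$ is \emph{Hodge generic} if the Mumford--Tate group of $M$ at that point is the generic one. The other points form a countable union of proper closed algebraic subvarieties \cite{BPS}. The connected monodromy group of an irreducible subvariety means that of its smooth locus. Primitivity is preserved by the changes of $S$ allowed in \S\ref{sec:data}.

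\begin{lemma}\label{lem:prim}
Suppose that $\cP$ is perfect, that $\cP/\cN$ is almost simple over $\QQ$, and that the period map of $\Gr^WM$ has discrete fibers. Then $M$ is primitive.
\end{lemma}

\begin{proof}
Let $S'\subset S_\CC$ be irreducible of positive dimension and contain a Hodge generic point. Let $\cP'\subset\cP$ be its connected monodromy group. By \cite[Theorem 1]{An92}, $\cP'$ is normal in the generic Mumford--Tate group, and hence in $\cP$. Its image in $\cP/\cN$ is nontrivial, since a polarized variation with finite monodromy has locally constant periods. That image is therefore all of $\cP/\cN$. Thus $\cP/\cP'$ is both unipotent and perfect, so it is trivial.
\end{proof}

\section{The bound on torsion}\label{sec:torsion}

In this section we prove Theorem A(a). Fix $g,n,j$ with $n\neq2j$, and put $r=2g$. A quantity is \emph{polynomially bounded} if it is at most $c([k:\QQ]h(A))^\kappa$, with $c,\kappa$ depending only on $g,n,j$.

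We may replace $k$ by an extension of degree bounded in terms of $g$. So we assume that all endomorphisms of $A$ are defined over $k$. Let $\mathcal Z$ be the center of $\End(A)\otimes\QQ$. Let $E$ be the compositum of $\QQ(i)$ and the Galois closures of the factors of $\mathcal Z$. Its degree $e$ is even and bounded in terms of $g$, and we assume that $E\subset k$.

\subsection{}
We use two estimates that are due to Masser and W\"ustholz \cite{MW94,MW95}. Versions that are explicit in $[k:\QQ]$ and $h(A)$, and involve no polarization, are given by Gaudron and R\'emond \cite{GR14,GR23}.

\begin{itemize}
\item[(E1)] If $B'$ is $k$-isogenous to $B=A^r$, there is a $k$-isogeny $B\to B'$ of polynomially bounded degree.
\item[(E2)] The discriminant of the ring $\End(A)$ is polynomially bounded.
\end{itemize}
In (E2) we take the discriminant with respect to the trace of the regular representation. The other usual normalizations differ from it by bounded factors.

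Let $R_\ell\subset\End(T_\ell A)$ be the $\ZZ_\ell$-span of the image of $G_k$. The first half of the next proof is the standard way of making Tate's conjecture effective; compare \cite{MWT}.

\begin{lemma}\label{lem:disc}
There is a polynomially bounded positive integer $\Delta$ such that, for every prime $\ell$, the discriminant of the form $\tr(xy\,|\,T_\ell A)$ on $R_\ell$ divides $\Delta$.
\end{lemma}

\begin{proof}
Put $\Lambda=H_1(A(\CC),\ZZ)$. Let $\mathcal C$ be the commutant of $\End(A)$ in $\End(\Lambda)$, and put $\mathcal C_\ell=\mathcal C\otimes\ZZ_\ell$. Then $R_\ell\subset\mathcal C_\ell$.

A basis of $\Lambda$ identifies $T_\ell B$ with $\End(T_\ell A)$, with $G_k$ acting by left multiplication. For $m\geq1$, the Galois stable lattices
\[
L_\ell=R_\ell+m\End(T_\ell A)
\]
are the Tate modules of an abelian variety $B'$ with a $k$-isogeny to $B$. By (E1) there are $f\in\End(B)$ and a polynomially bounded positive integer $b$ with
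\[
bL_\ell\subset f(T_\ell B)\subset L_\ell\qquad\text{for all }\ell .
\]
Left multiplication by $\mathcal C_\ell$ commutes with $f$, so it preserves $f(T_\ell B)$. Since $1\in L_\ell$, we get $b\,\mathcal C_\ell\subset L_\ell$. Now let $m$ run through the factorials. The bound on $b$ does not depend on $m$, so some value of $b$ occurs infinitely often. For that value,
\begin{equation}\label{eq:b}
b\,\mathcal C_\ell\subset R_\ell\subset\mathcal C_\ell\qquad\text{for all }\ell .
\end{equation}

It remains to bound the discriminant of $\mathcal C$. Let $(x_i)$ be a basis of $\End(A)$, let $(x_i^*)$ be the dual basis for the regular trace, and let $\delta$ be the discriminant. The map
\[
p(y)=\sum_i x_i\,y\,x_i^*
\]
is the orthogonal projection of $\End(\Lambda_\QQ)$ onto $\mathcal C_\QQ$ for the trace form. This can be checked over $\CC$ with matrix units. The lattice $\End(\Lambda)$ is unimodular and $\mathcal C$ is saturated in it. So the dual lattice of $\mathcal C$ is $p(\End(\Lambda))$, which lies in $\delta^{-1}\mathcal C$. By \eqref{eq:b} and (E2) we may take $\Delta=(b^2|\delta|)^{r^2}$.
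\end{proof}

By \eqref{eq:b}, the center of $R_\ell\otimes\QQ$ is $\mathcal Z\otimes\QQ_\ell$. The isotypic components of the Galois module $T_\ell A\otimes\overline\QQ_\ell$ are therefore the eigenspaces $V_\tau$ of $\mathcal Z$, indexed by the homomorphisms $\tau:\mathcal Z\to\overline\QQ_\ell$. Put $r_\tau=\dim V_\tau$.

\subsection{}
We first treat a tensor that is exactly invariant.

\begin{lemma}\label{lem:kempf}
There is a positive multiple $D_0$ of $r!$, depending only on $r$ and $n$, with the following property. Let $V$ be a vector space of dimension $r$ over an algebraically closed field $\Omega$ of characteristic zero. Let $\Gamma\subset\GL(V)\times\Omega^\times$ be a subgroup acting semisimply on $V$, with isotypic components $V_1,\dots,V_t$ of dimensions $r_1,\dots,r_t$. Suppose that some nonzero $w\in V^{\otimes n}$ satisfies $\gamma w=z^jw$ for all $(\gamma,z)\in\Gamma$. Then there are integers $n_i\geq0$ with sum $n$ such that
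\[
\prod_{i=1}^t\det(\gamma\,|\,V_i)^{D_0n_i/r_i}=z^{D_0j}\qquad\text{for all }(\gamma,z)\in\Gamma .
\]
\end{lemma}

\begin{proof}
The case $n=0$ is clear. Otherwise, decompose $V$ into irreducible submodules. Replacing $w$ by a nonzero component, we may assume that $w\in U_1\otimes\dots\otimes U_n$, where each $U_a$ is irreducible. Put $\mathcal G=\prod_a\SL(U_a)$.

Suppose that $0$ lies in the closure of $\mathcal Gw$. Kempf \cite[Theorem 3.4 and Corollary 3.5]{Ke} attaches to $w$ a proper parabolic subgroup $P(w)$ of $\mathcal G$. It depends only on the line $\Omega w$, and $P(xw)=xP(w)x^{-1}$ for $x\in\mathcal G$. A parabolic subgroup is its own normalizer, so $P(w)$ contains the stabilizer of that line. Each element of $\Gamma$ acts on the $U_a$ as an element of this stabilizer, up to a scalar on each factor. Hence $\Gamma$ preserves a nonzero proper subspace of some $U_a$, a contradiction.

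So there is a homogeneous $\mathcal G$-invariant polynomial $f$ of positive degree with $f(w)\neq0$. The dimensions of the $U_a$ range over a finite set, and each ring of invariants is finitely generated. Taking powers, we may therefore assume that $f$ has a degree $D_0$ that depends only on $r,n$ and is divisible by $r!$. Then
\[
z^{D_0j}f(w)=f(\gamma w)=f(w)\prod_{a=1}^n\det(\gamma\,|\,U_a)^{D_0/\dim U_a}.
\]
If $U_a\subset V_i$, the corresponding factor equals $\det(\gamma\,|\,V_i)^{D_0/r_i}$. Let $n_i$ be the number of such $a$.
\end{proof}

\subsection{}
Fix a positive multiple $D$ of $D_0$, depending only on $r$ and $n$, such that $\zeta^{D/r!}=1$ for every root of unity $\zeta$ of degree at most $r$ over $\QQ$. For $\sigma\in G_k$ put
\[
\Theta_\ell(\sigma)=\prod_{(n_\tau)}\Bigl(\prod_\tau\det(\sigma\,|\,V_\tau)^{Dn_\tau/r_\tau}-\chi(\sigma)^{Dj}\Bigr)\in\overline\ZZ_\ell .
\]
The outer product runs over the families of integers $n_\tau\geq0$ with sum $n$. It has at most $J=(n+1)^r$ factors. Let $v_\ell$ be the valuation on $\overline\QQ_\ell$ with $v_\ell(\ell)=1$.

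\begin{lemma}\label{lem:null}
There is a positive integer $q$, depending only on $g,n,j$, with the following property. If $T^{\otimes n}(-j)\otimes\QQ/\ZZ$ has a $G_k$-invariant element of order $\nu$, then
\[
v_\ell(\nu)\ \leq\ v_\ell(q)+q\,v_\ell(\Delta)+q\,v_\ell(\Theta_\ell(\sigma))
\]
for every prime $\ell$ and every $\sigma\in G_k$.
\end{lemma}

\begin{proof}
Fix an integer $1\leq m\leq r^2$, a partition $r=r_1+\dots+r_t$, and one coordinate on $(\QQ^r)^{\otimes n}$. There are finitely many such choices. For each we define an affine scheme $X$ of finite type over $\QQ$. Its coordinates are:
\begin{itemize}
\item pairs $(\gamma_a,z_a)\in\GL_r\times\mathbb G_m$ for $0\leq a\leq m$, together with their inverses;
\item the inverse of $\mathfrak d=\det(\tr\gamma_a\gamma_b)_{1\leq a,b\leq m}$;
\item $r\times r$ matrices $p_1,\dots,p_t$;
\item a tensor $w$ of order $n$ whose chosen coordinate is $1$.
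\end{itemize}
Let $R$ be the span of $\gamma_1,\dots,\gamma_m$. The dual basis $(\gamma_a^*)$ of $R$ for the trace form is polynomial in these coordinates. Membership in $R$ is thus expressed by the polynomial equation $x=\sum_{a\geq1}\tr(x\gamma_a^*)\gamma_a$. Put $\pi(x)=\sum_{a\geq1}\gamma_ax\gamma_a^*$. The equations of $X$ say that:
\begin{itemize}
\item[(i)] $R$ contains $1$, $\gamma_0$, the $p_i$ and all products $\gamma_a\gamma_b$;
\item[(ii)] the $p_i$ are orthogonal idempotents with sum $1$ and traces $r_i$, and they commute with the $\gamma_a$;
\item[(iii)] $\pi(\gamma_a)=\sum_ir_i^{-1}\tr(p_i\pi(\gamma_a))\,p_i$ for $1\leq a\leq m$.
\end{itemize}

At a geometric point of $X$, the space $R$ is an algebra with nondegenerate trace form, so it is semisimple. On each matrix factor of $R$, the map $\pi$ is a nonzero multiple of $x\mapsto\tr(x)\cdot1$. Hence $\pi(R)$ is the center of $R$. Conditions (ii) and (iii) therefore say exactly that the $p_i$ are the primitive central idempotents of $R$, with ranks $r_i$. The group generated by the $\gamma_a$ spans $R$. So it acts semisimply, and its isotypic components are the images of the $p_i$.

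Consider the regular function
\[
\Theta=\prod_{(n_i)}\Bigl(\prod_i\det(p_i\gamma_0+1-p_i)^{Dn_i/r_i}-z_0^{Dj}\Bigr)
\]
on $X$. Let $f_1,f_2,\dots$ be the coordinates of the tensors $\gamma_aw-z_a^jw$ for $0\leq a\leq m$. By Lemma \ref{lem:kempf}, $\Theta$ vanishes at every common zero of the $f_b$ on $X$. The Nullstellensatz gives an identity
\begin{equation}\label{eq:null}
q\,\Theta^q=\sum_bg_bf_b\qquad\text{on }X,
\end{equation}
where $q\geq1$ and the $g_b$ are polynomials in the coordinates with integer coefficients. Let $q'$ bound their degrees.

Now suppose $\ell\mid\nu$, as otherwise there is nothing to prove. The invariant element gives a primitive vector $w\in(T_\ell A)^{\otimes n}$ with $\sigma'w\equiv\chi(\sigma')^jw\pmod\nu$ for all $\sigma'\in G_k$. Scale $w$ by a unit so that one of its coordinates is $1$. By Nakayama's lemma, $R_\ell$ has a $\ZZ_\ell$-basis $\gamma_1,\dots,\gamma_m$ consisting of images of elements of $G_k$. Let $\gamma_0$ be the image of $\sigma$. Let the $z_a$ be the corresponding values of $\chi$, and let the $p_i$ be the projectors onto the $V_\tau$. This is a $\overline\QQ_\ell$-point of one of the schemes $X$. At this point $\Theta=\Theta_\ell(\sigma)$ and $v_\ell(f_b)\geq v_\ell(\nu)$.

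All coordinates of the point have valuation at least $-v_\ell(\Delta)$. For $\mathfrak d^{-1}$ this is Lemma \ref{lem:disc}. For $p_i$ it follows from Cramer's rule, since $\tr(p_i\gamma_a)$ is a sum of eigenvalues of $\gamma_a$ and so is integral. The other coordinates are integral. Evaluating \eqref{eq:null} gives
\[
v_\ell(q)+q\,v_\ell(\Theta_\ell(\sigma))\ \geq\ v_\ell(\nu)-q'v_\ell(\Delta).
\]
Finally, replace $q$ by a common multiple of the finitely many values of $q$ that is at least as large as every $q'$.
\end{proof}

\subsection{}
We next find Galois elements that act on all the determinants as a homothety would. We do not need them to be homotheties.

\begin{lemma}\label{lem:cft}
There is an open subgroup $U\subset\widehat\ZZ^\times$ of index at most $[k:E]$ such that, for each $a\in U$, some $\sigma\in G_k$ satisfies
\[
\chi(\sigma)=a^{-e},\qquad\det(\sigma\,|\,V_\tau)^{D/r_\tau}=a_\ell^{-eD/2}\quad\text{for all }\ell\text{ and }\tau .
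\]
\end{lemma}

\begin{proof}
Taking determinants over $\mathcal Z$ gives a character $\det_{\mathcal Z}:G_k\to(\mathcal Z\otimes\mathbb A_f)^\times$, whose component at $\tau$ is $\det(\cdot\,|\,V_\tau)$. It is a compatible system \cite[Chapter II]{Ri}, so it comes from an algebraic Hecke character \cite{Se,He}. Explicitly, there are a homomorphism of $\QQ$-tori $\mu:k^\times\to\mathcal Z^\times$ and a locally constant homomorphism $\psi:\mathbb A_k^\times\to\mathcal Z^\times$ extending $\mu$, such that
\[
{\det}_{\mathcal Z}(\rec_k x)=\psi(x)\,\mu(x_f)^{-1}.
\]
Here $\rec_k$ sends uniformizers to arithmetic Frobenius elements, and $x_f$ is the finite part of $x$.

Since $E$ is Galois and splits $\mathcal Z$, the cocharacter that $\mu$ attaches to an embedding of $k$ depends only on the restriction of that embedding to $E$. Hence $\mu=\mu_E\circ\mathrm N_{k/E}$ for a homomorphism of tori $\mu_E:E^\times\to\mathcal Z^\times$. Consider a factor of $\mathcal Z$ over which the corresponding summand of $H_1(A,\QQ)$ has dimension $\rho$. On this factor $\mu_E$ restricts to a power map on $\mathbb G_m\subset E^\times$. The Frobenius determinants have weight $\rho$, so the exponent is $e\rho/2$.

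View $\widehat\ZZ^\times$ inside $\mathbb A_E^\times$ and put
\[
U=\widehat\ZZ^\times\cap E^\times\,\mathrm N_{k/E}(\mathbb A_k^\times).
\]
By class field theory $U$ is open of index at most $[k:E]$. For $a\in U$, write $\mathrm N_{k/E}(x)=\alpha a$ with $\alpha\in E^\times$, and let $\sigma$ lift $\rec_kx$. Then $\chi(\sigma)=a^{-e}$. On the factor considered above,
\[
{\det}_{\mathcal Z}(\sigma)=\zeta\,a^{-e\rho/2},\qquad\text{where }\zeta=\psi(x)\mu_E(\alpha)^{-1}\in\mathcal Z^\times .
\]
Since $G_k$ is compact, $\zeta$ is a unit at every finite place. The Rosati involution is complex conjugation on $\mathcal Z$, so the Weil pairing gives $\det_{\mathcal Z}(\sigma)\,\overline{\det_{\mathcal Z}(\sigma)}=\chi(\sigma)^\rho$. Thus $\zeta\overline\zeta=1$, and $\zeta$ is a root of unity by Kronecker's theorem. Our choice of $D$ gives $\zeta^{D/\rho}=1$.
\end{proof}

\subsection{}
We can now prove Theorem A(a). Let $\nu$ be the order of an invariant element, and put $m=eD|n-2j|/2$. This is a positive integer because $n\neq2j$, and it is bounded in terms of $g,n,j$. For $a$ and $\sigma$ as in Lemma \ref{lem:cft}, every factor of $\Theta_\ell(\sigma)$ equals $a_\ell^{-eDn/2}-a_\ell^{-eDj}$. This is a unit times $a_\ell^m-1$. By Lemma \ref{lem:null},
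\[
\nu\ \text{ divides }\ q\,\Delta^q\,(a^m-1)^{qJ}\ \text{ in }\widehat\ZZ,\qquad\text{for all }a\in U .
\]

Let $\nu_1$ be the least positive integer such that $\nu$ divides $q\Delta^q\nu_1^{qJ}$. Then $a^m\equiv1\pmod{\nu_1}$ for all $a\in U$. This congruence has at most $2m^{\omega(\nu_1)}$ solutions, where $\omega$ counts distinct prime factors. Therefore
\[
\varphi(\nu_1)\leq2\,[k:E]\,m^{\omega(\nu_1)} .
\]
For fixed $m$ we have $\varphi(x)m^{-\omega(x)}\gg x^{1/2}$, so $\nu_1\ll[k:\QQ]^2$. Hence $\nu\leq q\Delta^q\nu_1^{qJ}$ is polynomially bounded. \qed

\section{The counting of split fibers}\label{sec:count}

In this section we prove Theorem A(b). We assume that $M$ is primitive and that $\dim S<u(M)$. Constants may now depend on the family.

\subsection{}
Theorem A(a) bounds the denominator of the grading $Y_s$.

\begin{prop}\label{prop:denom}
There are constants $c_1$ and $\kappa\geq1$ such that
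\[
\nu(s)\leq c_1\bigl([K(s):K]\,h(\cA_s)\bigr)^\kappa\qquad\text{for all }s\in\Sigma(M).
\]
\end{prop}

\begin{proof}
Put $\Lambda=W_{-1}\End(M_{\ZZ,s})$. The weight filtration on $M_{\ZZ,s}$ is saturated, so it has an integral grading $Y_0$. For $\sigma\in G_{K(s)}$ we have $\sigma Y_0\sigma^{-1}-Y_0\in\Lambda\otimes\widehat\ZZ$, while $Y_s$ commutes with $\sigma$. The class of $Y_s-Y_0$ in $\Lambda\otimes\QQ/\ZZ$ is therefore Galois invariant. Its order is $\nu(s)$.

The exponent of the invariants in $\Lambda\otimes\QQ/\ZZ$ is at most the product of the exponents of the invariants in the groups $\Gr^W_w\Lambda\otimes\QQ/\ZZ$. By (F2), each of these groups maps equivariantly to a sum of groups $T(\cA_s)^{\otimes n}(-j)\otimes\QQ/\ZZ$ with $2j-n=w<0$. The kernel is finite, of order independent of $s$. Now apply Theorem A(a).
\end{proof}

\subsection{}
We use three known results.

\begin{itemize}[wide]
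\item[(R1)] \emph{Definability and boundedness} (\cite{BP}; see also \cite[\S\S4--5]{BBKT}). The space $S(\CC)$ has a finite cover by simply connected definable open sets $\mathcal U$ with the following properties. In a flat basis of $M_\ZZ$ on $\mathcal U$, the period map $\Phi:\mathcal U\to\check D$ is definable. The real grading given by the $\mathfrak{sl}_2$-splitting of $(F_s,W)$ is bounded on $\mathcal U$. When there is a real grading that preserves $F_s$, it is this one. One takes for the $\mathcal U$ sectors in the coordinate polydiscs of a normal crossings compactification.

\item[(R2)] \emph{Ax--Schanuel} (\cite{Ch,GK}). Let $V\subset\check D$ be an irreducible algebraic subvariety, and let $X$ be an irreducible analytic component of $\Phi^{-1}(V)$. If $\dim X>\dim S-\operatorname{codim}V$, then $X$ lies in a proper weakly special subvariety of $S_\CC$. The connected monodromy group of such a subvariety is strictly smaller than $\cP$.

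\item[(R3)] \emph{Point counting} (\cite[Theorem 1.10]{PW}). Let $X\subset\RR^b$ be definable and let $\eta>0$. There is a definable subset $X_\eta\subset X$ such that each point of $X_\eta$ lies on a connected positive-dimensional semialgebraic subset of $X$, and $X\setminus X_\eta$ has $O(Q^\eta)$ rational points of multiplicative height at most $Q$.
\end{itemize}

\subsection{}
Fix a chart $\mathcal U$ as in (R1). Let $\mathcal U'\subset\mathcal U$ be the set of points $s$ at which some real grading preserves $F_s$, and call that grading $\beta(s)$. By \S\ref{sec:grading} and (R1), $\beta$ is a bounded definable map from $\mathcal U'$ to a space of real matrices. For $s\in\Sigma(M)\cap\mathcal U$ we have $\beta(s)=Y_s$. This is a rational point of height $O(\nu(s))$.

\begin{lemma}\label{lem:arc}
Let $\gamma:[0,1)\to\mathcal U'$ be an injective continuous definable arc. Suppose that the image of $\beta\circ\gamma$ lies in a semialgebraic set of dimension at most $1$. Then $\gamma(0)$ is not Hodge generic.
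\end{lemma}

\begin{proof}
On some interval $(0,\delta)$, both $\gamma$ and $\beta\circ\gamma$ are real analytic \cite{DM}. Near a point of this interval they extend to holomorphic maps $s(z)$ and $Y(z)$ on a disc. By analytic continuation, $Y(z)$ is a grading that preserves $F_{s(z)}$, and it lies in a complex algebraic set $C$ of gradings with $\dim C\leq1$.

By Lemma \ref{lem:codim}, $\Phi(s(z))$ stays in an irreducible subvariety $V\subset\check D$ with
\[
\operatorname{codim}V\ \geq\ u(M)-1\ \geq\ \dim S .
\]
The map $s(z)$ is not constant. So its image lies in a component of $\Phi^{-1}(V)$ of positive dimension, and (R2) applies. We obtain a closed irreducible subvariety $S'$ of positive dimension that contains this image and has connected monodromy group smaller than $\cP$. By analyticity $S'$ contains $\gamma((0,\delta))$, and hence $\gamma(0)$. Since $M$ is primitive, $S'$ has no Hodge generic point.
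\end{proof}

\begin{prop}\label{prop:count}
For every $\eta>0$ there are a proper closed subset $Z\subset S$, defined over $K$, and a constant $c_2$ such that
\[
\#\{s\in\Sigma(M)\setminus Z:\nu(s)\leq Q\}\leq c_2Q^\eta\qquad\text{for all }Q\geq1 .
\]
\end{prop}

\begin{proof}
Work first in one chart. Let $\mathcal U'_0$ be the definable set of points of $\mathcal U'$ that are not isolated in their fiber under $\beta$. On the complement of $\mathcal U'_0$, the map $\beta$ has finite fibers. So this complement is a finite union of definable sets $\mathcal U'_1,\dots,\mathcal U'_b$, each mapped homeomorphically by $\beta$ onto a definable set $X_i$. With the notation of (R3), put
\[
\mathcal E=\mathcal U'_0\ \cup\ \bigcup_{i=1}^b\bigl(\mathcal U'_i\cap\beta^{-1}((X_i)_\eta)\bigr).
\]
By (R3), there are $O(Q^\eta)$ points $s\in\Sigma(M)\cap\mathcal U$ outside $\mathcal E$ with $\nu(s)\leq Q$.

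Every point of $\mathcal E$ is the starting point of an arc as in Lemma \ref{lem:arc}. For a point of $\mathcal U'_0$, curve selection gives an arc inside its fiber. For the other points, take a semialgebraic arc in $X_i$ and lift it to $\mathcal U'_i$. So $\mathcal E$ has no Hodge generic point. By \S\ref{sec:generic}, it lies in a countable union of proper closed algebraic subvarieties.

The set $\mathcal E$ is definable, so it is a finite union of connected real analytic cells \cite{DM}. By Baire's theorem and analytic continuation, each cell lies in a single one of these subvarieties. Thus $\mathcal E$ is not Zariski dense.

Now take the union of the sets $\mathcal E\cap S(\overline K)$ over the finitely many charts. Its Zariski closure is a proper closed subset defined over $\overline K$. Let $Z$ be the union of its finitely many conjugates over $K$.
\end{proof}

\subsection{}
We can now prove Theorem A(b). We may assume $\varepsilon\leq1$. Apply Proposition \ref{prop:count} with $\eta=\varepsilon/(2\kappa)$, where $\kappa$ comes from Proposition \ref{prop:denom}.

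Let $s\in\Sigma(M)\setminus Z$ satisfy $h(\cA_s)\leq H$, and put $d=[K(s):K]$. By (F3), all $d$ conjugates of $s$ lie in $\Sigma(M)\setminus Z$. They have the same degree and the same Faltings height. Propositions \ref{prop:denom} and \ref{prop:count} give
\[
d\ \ll\ (dH)^{\kappa\eta}\ \leq\ (dH)^{1/2}.
\]
So $d\ll H$, and then $\nu(s)\ll H^{2\kappa}$. Applying Proposition \ref{prop:count} again, the total number of such points $s$ is $O(H^{2\kappa\eta})=O(H^\varepsilon)$.

For the last assertion of (b), choose $\varepsilon$ with $a\varepsilon<1$. Suppose $s\in\Sigma(M)\setminus Z$ has $h(\cA_s)\leq ad^a$. Counting its conjugates gives $d\ll d^{a\varepsilon}$. So $d$ is bounded, and hence so is $h(\cA_s)$. By the first assertion there are only finitely many such points. \qed

\section{Application to blended extensions and Ceresa classes}\label{sec:app}

\subsection{}\label{sec:nondeg}
We first prove Theorem A(c). A section $P$ of an abelian scheme $\mathcal B\to S$ is \emph{non-degenerate} if its Betti map has real rank $2\dim S$ at some point. For such a section, Dimitrov, Gao and Habegger \cite[Theorem B.1]{DGH} prove an inequality
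\[
\widehat h(P(s))\geq c_3h_S(s)-c_4,\qquad c_3>0,
\]
at the algebraic points of a dense open subset of $S$. Here $h_S$ is an ample Weil height and $\widehat h$ is the fiberwise N\'eron--Tate height.

Suppose that the 1-motive $[\ZZ\to\mathcal B]$, $1\mapsto P$, lies in the tannakian category generated by $M$. For $s\in\Sigma(M)$ its fiber is semisimple. Its Hodge realization then splits, so $P(s)$ is torsion. Thus $h_S$ is bounded on the points of $\Sigma(M)$ in that open subset. The same holds for $h(\cA_s)$, which is $O(\max(1,h_S(s)))$. By Theorem A(b), all but finitely many of these points lie in a proper closed subset. \qed

\begin{cor}
Let $M$ satisfy the hypotheses of Theorem A(c) and have three weights. Let $A_1,A_2,A_3$ be its graded pieces, in increasing order of weight, and write $M$ as a blended extension of $N$ by $L$. There is a proper closed subset $Z\subset S$ such that
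\[
\Ext^1_{\langle M_s\rangle^\otimes}(A_{3,s},A_{1,s})\neq0
\]
for every $s\in S(\overline K)\setminus Z$ at which $L_s$ and $N_s$ both split.
\end{cor}

\begin{proof}
Let $Z$ be the Zariski closure of $\Sigma(M)$. If $L_s$ and $N_s$ split, then $M_s$ is the direct sum of $A_{2,s}$ and an extension of $A_{3,s}$ by $A_{1,s}$. For $s\notin Z$ this extension does not split.
\end{proof}

In the notation of \cite[Theorem A]{Es}, at these points $\fu_{-1}(M_s)=0$ and $\fu_{-2}(M_s)\neq0$. The case of interest is when $(L,N)$ is given by the section $P$ and $\mathcal B$ has relative dimension $\dim S$. The Betti map is then generically a local diffeomorphism, so the points where $L_s$ and $N_s$ split are Zariski dense. The motive $\underline{\operatorname{Hom}}(A_3,A_1)$ need not be of Tate type.

\subsection{}
Let $g\geq3$. Let $S$ be a component of the moduli space of smooth curves of genus $g$ with level $3$ structure, and let $\cA$ be the relative Jacobian. After shrinking $S$, the Ceresa cycle defines an extension $M$ of $\mathbbm1$ by the primitive part $V$ of $\bigwedge^3h_1(\cA)(-1)$.

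\begin{cor}
For every $\varepsilon>0$ there is a proper closed subset $Z\subset S$ with the following property. The number of points $s\in S(\overline\QQ)\setminus Z$ such that $M_s$ splits as a Nori motive and $h(\cA_s)\leq H$ is $O(H^\varepsilon)$.
\end{cor}

\begin{proof}
By Johnson's work, in the form given by Hain \cite{Ha95}, the monodromy group is $V\rtimes\mathrm{Sp}_{2g}$. This group is perfect, and the Torelli map has discrete fibers. So $M$ is primitive by Lemma \ref{lem:prim}. Since $V$ has weight $-1$,
\[
u(M)=\frac12\left(\binom{2g}3-2g\right)>3g-3=\dim S .
\]
Apply Theorem A(b).
\end{proof}

\begin{rem}\label{rem:height}
The height inequality of \cite{GZ} does not turn this corollary into a statement of non-density. One would need to know that the Beilinson--Bloch height of the cycle vanishes as soon as $M_s$ splits. That height is attached to a blended extension with graded pieces $\QQ(1)$, $V_s$ and $\mathbbm1$. When $M_s$ splits, what remains of it is an extension of $\mathbbm1$ by $\QQ(1)$ in Nori's category, which is not known to come from a 1-motive. So this route to the missing height bound meets the same case of Deligne's conjecture as \cite{Es}.
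\end{rem}

\end{document}
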